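\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{organization*}{Organization}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\epsilon}{\varepsilon}

\title[Separation distance of the Gaussian pyramid]{The separation distance of the Gaussian pyramid and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Pyramid, separation distance, Gaussian isoperimetry, multi-bubble problem}

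\begin{document}

\begin{abstract}
Gromov's separation distance measures how far apart several sets of prescribed measures can be placed. We determine it on the infinite dimensional Gaussian pyramid, for any number of sets and any measures. The optimal sets are the normal cones at the vertices of a regular simplex, and they are unique. The same value is a sharp upper bound for weak limits of nonnegatively curved weighted manifolds with Bakry--\'Emery Ricci curvature at least one. These results come from an inequality which allows a different distance for each pair of sets. Letting the distances tend to zero, we obtain a short proof of the Gaussian multi-bubble inequality of Milman and Neeman, and extend it to all Euclidean surface tensions.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper is about the separation distance of pyramids. We begin by recalling where this invariant comes from and what is known about its values.

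A \emph{pm-space} $X=(X,d,m)$ is a complete separable metric space with a Borel probability measure. Gromov \cite{G} compactified the space of pm-spaces by objects called \emph{pyramids}, so that sequences of spaces of unbounded dimension have limits. The central example is the Gaussian pyramid $\Gamma^\infty$, the limit of the standard Gaussian spaces $\Gamma^n=(\R^n,|\cdot|,\gamma^n)$. It is also the limit of the spheres $\mathbb S^n(\sqrt n)$, by a theorem of Shioya \cite{S:sphere}.

Pyramids are studied through their numerical invariants. Ozawa and Shioya \cite{OS} extended Gromov's observable diameter and separation distance to pyramids. Esaki, Kazukawa and Mitsuishi \cite{EKM} developed a general theory of such extensions, and calculated the variance, the Poincar\'e constant and the logarithmic Sobolev constant of $\Gamma^\infty$. See \cite{GSV,SY} for later developments. These three invariants, and the observable diameter, test one real function at a time, and each has the same value on $\Gamma^\infty$ as on $\Gamma^1$.

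The separation distance tests several sets at once. For $\kappa=(\kappa_1,\dots,\kappa_N)$, it is defined by
\[
\Sep(X;\kappa):=\sup\Big\{\min_{i\ne j}d(A_i,A_j)\ \Big|\ A_i\subset X\text{ is closed},\ m(A_i)\ge\kappa_i\Big\}.
\]
It characterizes dissipation \cite{G,OS,EKM} and is tied to the higher eigenvalues of the Laplacian \cite{CGY,FS}. For $N=2$, its value on $\Gamma^\infty$ is given by the Gaussian isoperimetric theorem of Sudakov--Tsirelson \cite{ST} and Borell \cite{B}: two opposite half-spaces are optimal. For $N\ge3$ there are upper bounds in terms of eigenvalues \cite{CGY,GH}, but to our knowledge the value has not been determined.

\begin{question}\label{q:main}
What is $\Sep(\Gamma^\infty;\kappa_1,\dots,\kappa_N)$, and which sets are optimal? Is the Gaussian pyramid extremal among limits of positively curved spaces?
\end{question}

To state the answer, we set
\[
\mathcal K_N:=\{\kappa\in(0,1)^N\mid\kappa_1+\dots+\kappa_N<1\}\qquad(N\ge2).
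\]
For $a\in\R^N$ and $r\ge0$, consider the cones
\[
C_i(a,r):=\{x\in\R^N\mid x_i+a_i\ge x_j+a_j+r/\sqrt2\ \text{ for all }j\ne i\}.
\]
They are the normal cones at the vertices of a regular simplex with edge length $r$, and their mutual distances equal $r$. With $\Phi(t):=\gamma^1((-\infty,t])$, their measures are
\[
\Psi_i(a,r):=\gamma^N(C_i(a,r))=\int_\R\prod_{j\ne i}\Phi\Big(t+a_i-a_j-\frac r{\sqrt2}\Big)\,d\gamma^1(t).
\]

\begin{theorem}\label{thm:sep}
Let $\kappa\in\mathcal K_N$. There is exactly one $r>0$ for which the system $\Psi_i(a,r)=\kappa_i$, $1\le i\le N$, has a solution $a\in\R^N$. Denoting it by $R(\kappa)$, we have
\begin{align*}
\Sep(\Gamma^n;\kappa)&=R(\kappa)\quad\text{if }N-1\le n\le\infty,\\
\Sep(\Gamma^n;\kappa)&<R(\kappa)\quad\text{if }1\le n<N-1.
\end{align*}
\end{theorem}

For instance, if all $\kappa_i$ equal $\kappa_0$, then $R=R(\kappa)$ is determined by
\[
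\int_\R\Phi(t-R/\sqrt2)^{N-1}\,d\gamma^1(t)=\kappa_0.
\]
Unlike the four invariants above, the separation distance detects the dimension of a Gaussian space.

Next we turn to comparison geometry. For $K>0$, we call a pm-space \emph{$K$-curved} if it is a complete connected Riemannian manifold $(M,g)$ without boundary, with a smooth probability measure $e^{-\psi}\mathrm{vol}_g$, such that
\[
\sec_g\ge0\quad\text{and}\quad\mathrm{Ric}_g+\mathrm{Hess}_g\psi\ge Kg.
\]
Gaussian spaces, symmetric spaces of compact type and their products are examples, for suitable $K$.

\begin{theorem}\label{thm:curv}
Let a pyramid $P$ be the weak limit of pm-spaces each of which is dominated by a $K$-curved space. Then, for all $N\ge2$ and $\kappa\in\mathcal K_N$,
\[
\Sep(P;\kappa)\le R(\kappa)/\sqrt K.
\]
Equality holds for $P=K^{-1/2}\Gamma^\infty$.
\end{theorem}

Both theorems follow from the next inequality, which is the main result of the paper. A \emph{partition of unity} on $\R^k$ means a family of Borel functions $\beta_i:\R^k\to[0,1]$ with $\sum_i\beta_i=1$. We write $\phi_k$ for the density of $\gamma^k$.

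\begin{theorem}\label{thm:main}
Let $X$ be $1$-curved and let $v_1,\dots,v_N\in\R^k$. Let $A_1,\dots,A_N$ be disjoint Borel subsets of $X$ with
\[
d(A_i,A_j)\ge|v_i-v_j|\quad\text{for all }i\ne j.
\]
Then, for every Borel partition $B_1,\dots,B_N$ of $\R^k$, there is an index $i$ such that
\[
m(A_i)\le\gamma^k(B_i+v_i).
\]
More generally, for every partition of unity $(\beta_i)_{i=1}^N$ on $\R^k$, there is an index $i$ such that $m(A_i)\le\int\beta_i(y)\phi_k(y+v_i)\,dy$.
\end{theorem}

No relation between $N$, $k$ and $\dim X$ is assumed. The theorem is sharp for every choice of distinct points $v_i$. Indeed, for $c\in\R^N$, consider the \emph{Laguerre cells}
\[
B_i(v,c):=\{y\in\R^k\mid\ip y{v_i}+c_i\ge\ip y{v_j}+c_j\ \text{ for all }j\},
\]
which partition $\R^k$ up to null sets. If $y\in B_i(v,c)$ and $y'\in B_j(v,c)$, then $\ip{y-y'}{v_i-v_j}\ge0$. Hence the sets $A_i=B_i(v,c)+v_i$ in $\Gamma^k$ satisfy the hypothesis, and give equality for every $i$. When the $v_i$ are the vertices of a simplex, there is no other equality case in a Gaussian space.

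\begin{theorem}\label{thm:unique}
Let $v_1,\dots,v_N\in\R^{N-1}$ be affinely independent, where $N\ge2$, and let $B_i=B_i(v,c)$. Suppose that Borel sets $A_i\subset\R^n$ satisfy
\[
d(A_i,A_j)\ge|v_i-v_j|\quad\text{and}\quad\gamma^n(A_i)=\gamma^{N-1}(B_i+v_i)
\]
for all $i\ne j$. Then there is a linear map $U:\R^n\to\R^{N-1}$ with $UU^*=\mathrm{id}$ such that $A_i=U^{-1}(B_i+v_i)$ up to null sets. In particular, $n\ge N-1$.
\end{theorem}

The closest earlier result is the Gaussian multi-bubble theorem of Milman and Neeman \cite{MN}; see \cite{C+,H} for partial results. It states that, for $N\le n+1$, the Voronoi cells of $N$ equidistant points have the least Gaussian perimeter among the partitions of $\R^n$ with the same measures, and that they are the only minimizers. This corresponds to the limit $r\to0$ of our problem. For two sets, one passes from perimeter to positive distance by integrating along neighborhoods. That argument is not available for three or more sets, because their neighborhoods do not form a partition.

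In the other direction, Theorem \ref{thm:main} implies the multi-bubble inequality, even with weights. For a partition $\Omega=(\Omega_i)_{i=1}^N$ of $\R^n$ into sets of locally finite perimeter, with reduced boundaries $\partial^*\Omega_i$, we set
\[
\Per_v(\Omega):=\sum_{i<j}|v_i-v_j|\int_{\partial^*\Omega_i\cap\partial^*\Omega_j}\phi_n\,d\mathcal H^{n-1}.
\]

\begin{theorem}\label{thm:bubble}
Let $v_1,\dots,v_N\in\R^k$ be distinct, and let $B=(B_i(v,c))_i$. For every $n$ and every such partition $\Omega$ of $\R^n$ with $\gamma^n(\Omega_i)=\gamma^k(B_i)$ for all $i$, we have
\[
\Per_v(\Omega)\ge\Per_v(B).
\]
\end{theorem}

All positive measures of total sum one arise from some $c$ (Lemma \ref{lem:laguerre}). The inequality of \cite{MN} is the case of a regular simplex.

Let us describe the proof of Theorem \ref{thm:main}. We maximize a smoothed measure of its failure, varying the sets, the partition, \emph{and the points $v_i$}. Then we move the gap between $A_i$ and $A_j$ with the constant normal speed $\ip w{v_i-v_j}/|v_i-v_j|$, where $w\in\R^k$. Stationarity in the $v_i$ shows that a translation of the model cancels the first order change of every measure. The second order change, averaged over $w$, has the wrong sign for a maximum. No regularity theory is needed.

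Two ideas are borrowed. Variations with constant normal speed are the ``inward fields'' of \cite{MN}, and our use of translations in the proof of Theorem \ref{thm:unique} is also modelled on that paper. Letting the weights vary together with the competitor is the ``unification'' method, which Lawlor \cite{L} applied to Euclidean double bubbles.

\begin{remark}
The condition $\sec_g\ge0$ is used only once, to compare angles in Lemma \ref{lem:angle}. We do not know whether Theorem \ref{thm:curv} holds under the Ricci bound alone. We also do not treat the equality case of Theorem \ref{thm:bubble}.
\end{remark}

\begin{organization*}
Section \ref{sec:prelim} collects the definitions and standard facts that we use. In Section \ref{sec:main} we prove Theorem \ref{thm:main}, and in Section \ref{sec:equality} we prove Theorem \ref{thm:unique}. Theorems \ref{thm:sep}, \ref{thm:curv} and \ref{thm:bubble} are deduced in Section \ref{sec:appl}.
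\end{organization*}

\section{Preliminaries}\label{sec:prelim}

\subsection{Pyramids and separation distance}
Our reference for this subsection is \cite{S}. A pm-space $X$ \emph{dominates} $Y$ if some $1$-Lipschitz map pushes $m_X$ to $m_Y$. A \emph{pyramid} is a nonempty family of isomorphism classes of pm-spaces which is directed and downward-closed for this order, and closed for Gromov's box distance. Weak convergence of pyramids is Kuratowski convergence for that distance. A pm-space is identified with the pyramid of the spaces it dominates, and $\Gamma^\infty$ is the weak limit of $\Gamma^n$. We write $tX$ and $tP$ for the result of multiplying all metrics by $t$.

The separation distance is monotone under domination, and $\Sep(tX;\kappa)=t\,\Sep(X;\kappa)$. Write $\kappa-\epsilon:=(\kappa_i-\epsilon)_i$. For a pyramid $P$, one defines
\[
\Sep(P;\kappa):=\lim_{\epsilon\to0+}\sup_{X\in P}\Sep(X;\kappa-\epsilon).
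\]

\begin{theorem}[\cite{OS}]\label{thm:limit}
If pm-spaces $X_n$ converge weakly to a pyramid $P$, then
\[
\Sep(P;\kappa)=\lim_{\epsilon\to0+}\liminf_{n\to\infty}\Sep(X_n;\kappa-\epsilon).
\]
\end{theorem}

\subsection{Lipschitz functions on curved spaces}
Let $X$ be $1$-curved and fix $o\in X$. We denote by $\Lip_1(X)$ the set of real $1$-Lipschitz functions, and by $P_t$ the heat semigroup which is symmetric in $L^2(m)$. We use the following classical facts. See \cite[Chapters 3 and 5]{BGL} for (1) and (2), and \cite[Chapter 2]{CE} for (3).

\begin{proposition}\label{prop:facts}
\begin{enumerate}
\item We have $C_0:=\int e^{2d(o,\cdot)}\,dm<\infty$.
\item If $f\in\Lip_1(X)$, then $e^tP_tf\in\Lip_1(X)$. For Lipschitz functions $\rho$ and $f$,
\[
\lim_{t\to0+}\frac1t\int\rho\,(f-P_tf)\,dm=\int\ip{\nabla\rho}{\nabla f}\,dm.
\]
\item (Toponogov.) If two minimal geodesics from a point have unit initial vectors $\xi,\xi'$, lengths $\ell,\ell'$ and endpoints $y,y'$, then
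\[
d(y,y')^2\le\ell^2+\ell'^2-2\ell\ell'\ip\xi{\xi'}.
\]
\end{enumerate}
\end{proposition}

The next lemma concerns Kantorovich potentials of $L^1$ optimal transport. We include its short proof.

\begin{lemma}\label{lem:potential}
Let $\rho_+,\rho_-$ be bounded nonnegative Lipschitz functions, and put $\rho:=\rho_+-\rho_-$. Suppose that $f$ maximizes $\int\rho f\,dm$ on $\Lip_1(X)$ and is bounded on $\supp\rho_-$. Then the following hold.
\begin{enumerate}
\item $\int\rho_+\,dm=\int\rho_-\,dm$.
\item $\int\ip{\nabla\rho}{\nabla f}\,dm\ge\int\rho f\,dm$.
\item If $\rho_+(x)>0$, then $f(x)-f(y)=d(x,y)$ for some $y\in\supp\rho_-$. If moreover $y\ne x$ and $f$ is differentiable at $x$, then $-\nabla f(x)$ is the unit initial vector of a minimal geodesic from $x$ to $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), compare $f$ with $f\pm1$. For (2), divide the inequality $\int\rho\,(e^tP_tf-f)\,dm\le0$ by $t$ and let $t\to0$.

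Suppose that $\rho_+(x)>0$. By (1), $\supp\rho_-$ is nonempty. Since closed balls are compact, we can define
\[
\tilde f:=\min_{y\in\supp\rho_-}\big(f(y)+d(\cdot,y)\big).
\]
This function is $1$-Lipschitz, satisfies $\tilde f\ge f$, and equals $f$ on $\supp\rho_-$. Maximality gives $\int\rho_+(\tilde f-f)\,dm\le0$, and hence $\tilde f(x)=f(x)$ by continuity. This provides $y$. Along a minimal geodesic from $x$ to $y$, the function $f$ decreases with unit speed. As $|\nabla f(x)|\le1$, the last assertion follows.
\end{proof}

\subsection{Gaussian integrals}
For a Borel function $\beta:\R^k\to[0,1]$, we set
\[
b_\beta(z):=\int\beta(y)\phi_k(y+z)\,dy\qquad(z\in\R^k).
\]
This function is smooth and $1$-Lipschitz, and $b_{1_B}(z)=\gamma^k(B+z)$. We have
\begin{gather}
b_{\beta(\cdot-w)}(z-w)=b_\beta(z),\label{eq:translate}\\
\frac d{d\tau}\Big|_{\tau=0}b_{\beta(e^{-\tau}\cdot)}(z)=-\Delta b_\beta(z)-\ip z{\nabla b_\beta(z)}.\label{eq:dilate}
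\end{gather}
For \eqref{eq:dilate}, differentiate $\int\beta(y)e^{k\tau}\phi_k(e^\tau y+z)\,dy$ and use the identity $k\phi_k(x)+\ip x{\nabla\phi_k(x)}=-\Delta\phi_k(x)$.

We also recall a well-known fact.

\begin{lemma}\label{lem:laguerre}
Let $v_1,\dots,v_N\in\R^k$ be distinct, and let $u_i>0$ with $\sum_iu_i=1$. Then there is $c\in\R^N$ with $\gamma^k(B_i(v,c))=u_i$ for all $i$.
\end{lemma}

\begin{proof}
The function $c\mapsto\int\max_i(\ip y{v_i}+c_i)\,d\gamma^k(y)-\ip cu$ is unchanged when a constant is added to all $c_i$, and is at least $\max_ic_i-\ip cu$. Hence it attains its minimum. Its partial derivatives are $\gamma^k(B_i(v,c))-u_i$.
\end{proof}

\section{Comparison inequality for separated sets}\label{sec:main}

In this section we prove Theorem \ref{thm:main} by contradiction. The space $X$ and the dimension $k$ are fixed.

\subsection{Minimal counterexamples}
A \emph{counterexample of size $N$} consists of disjoint Borel sets $A_i\subset X$, points $v_i\in\R^k$ and a partition of unity $(\beta_i)$, indexed by $1\le i\le N$, such that
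\[
d(A_i,A_j)\ge|v_i-v_j|\ \text{ for all }i\ne j,\qquad m(A_i)>b_{\beta_i}(v_i)\ \text{ for all }i.
\]
Assume that a counterexample exists, and let $N$ be the least size. Then $N\ge2$. By \eqref{eq:translate}, we may always normalize $v_1=0$.

\begin{lemma}\label{lem:collision}
For all $c,\Lambda>0$ there is $\eta>0$ with the following property. If a counterexample of size $N$ satisfies $m(A_i)-b_{\beta_i}(v_i)\ge c$ and $|v_i-v_j|\le\Lambda$ for all $i,j$, then $|v_i-v_j|\ge\eta$ for all $i\ne j$.
\end{lemma}

\begin{proof}
Otherwise there are such counterexamples $(A_i^n,v_i^n,\beta_i^n)$ with $v_1^n=0$ for which each $v_i^n$ converges, and the limits take only $N'<N$ distinct values $z_1,\dots,z_{N'}$. Put $I_\alpha:=\{i\mid v_i^n\to z_\alpha\}$, and fix $\tau\in(0,1)$ with $(1-\tau)\Lambda<c$. If $n$ is large, then for $i\in I_\alpha$ and $j\in I_{\alpha'}$ we have
\[
|v_i^n-\tau z_\alpha|<c\quad\text{and}\quad|v_i^n-v_j^n|\ge\tau|z_\alpha-z_{\alpha'}|.
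\]
The first inequality gives $m(A_i^n)>b_{\beta_i^n}(\tau z_\alpha)$. Therefore the sets $\bigcup_{i\in I_\alpha}A_i^n$, the points $\tau z_\alpha$ and the functions $\sum_{i\in I_\alpha}\beta_i^n$ form a counterexample of size $N'$. This contradicts the choice of $N$.
\end{proof}

Take a counterexample of size $N$. Its points are distinct by the lemma. Multiplying them by a number slightly less than one, we obtain data $(\bar A_i,\bar v_i,\bar\beta_i)$ and constants $\theta\in(0,1)$ and $\bar s,\bar c>0$ such that
\begin{equation}\label{eq:start}
d(\bar A_i,\bar A_j)\ge|\bar v_i-\bar v_j|+4\bar s,\qquad m(\bar A_i)-b_{\bar\beta_i}(\theta\bar v_i)\ge\bar c
\end{equation}
for all $i\ne j$. These data are fixed for the rest of the section.

\subsection{A variational problem}
Let $\delta\in(0,1/2]$ and $\epsilon\in(0,\bar s]$ be parameters, to be chosen later in this order. Take a smooth function $h:\R\to[0,1]$ with
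\[
h=0\text{ on }(-\infty,0],\qquad h'>0\text{ on }(0,\epsilon),\qquad h=1\text{ on }[\epsilon,\infty).
\]

\begin{definition}
A \emph{configuration} $(f,v,\beta,s)$ consists of functions $f_{ij}=-f_{ji}\in\Lip_1(X)$ for $i\ne j$, points $v_i\in\R^k$, a partition of unity $(\beta_i)$ on $\R^k$, and a number $s\ge\epsilon$. For a configuration, we set
\begin{gather*}
r_{ij}:=|v_i-v_j|,\qquad t_{ij}:=f_{ij}-\frac{r_{ij}}2-s,\qquad H_i:=\prod_{j\ne i}h(t_{ij}),\\
q_i:=\int H_i\,dm-b_{\beta_i}(\theta v_i),\qquad J:=\sum_{i=1}^N\log q_i+\delta s^{1-\delta}.
\end{gather*}
We put $J:=-\infty$ if some $q_i\le0$.
\end{definition}

Here $H_i$ plays the role of $1_{A_i}$. The extra variable $s$ will control the error caused by the smoothing. The function $H_i$ is supported in the closed set $E_i:=\bigcap_{j\ne i}\{t_{ij}\ge0\}$. Since $f_{ij}$ is $1$-Lipschitz,
\begin{equation}\label{eq:E}
d(E_i,E_j)\ge r_{ij}+2s\qquad(i\ne j).
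\end{equation}

\begin{lemma}\label{lem:exist}
The functional $J$ attains its maximum. There are constants $\Lambda,c_0,\eta>0$, independent of $\delta$ and $\epsilon$, such that every maximizer satisfies
\begin{equation}\label{eq:apriori}
q_i\ge c_0,\qquad\eta\le r_{ij}\le\Lambda\quad(i\ne j),\qquad s\le\Lambda.
\end{equation}
\end{lemma}

\begin{proof}
Consider the configuration given by $f_{ij}=\frac12(d(\cdot,\bar A_j)-d(\cdot,\bar A_i))$, $\bar v$, $\bar\beta$ and $\bar s$. By \eqref{eq:start}, it has $t_{ij}\ge\bar s\ge\epsilon$ on $\bar A_i$. Thus $H_i=1$ on $\bar A_i$, and $J\ge N\log\bar c$.

Now take any configuration with $J\ge N\log\bar c$. By \eqref{eq:E}, one of $E_i$ and $E_j$ is contained in $\{2d(o,\cdot)\ge r_{ij}+2s\}$. Hence $\min\{q_i,q_j\}\le C_0e^{-r_{ij}-2s}$. Since every $q_l$ is at most one and $\delta s^{1-\delta}\le1+s$, we get
\[
N\log\bar c\le\log C_0-r_{ij}-s+1.
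\]
So $r_{ij}+s\le\Lambda:=1+\log C_0-N\log\bar c$, and then $q_i\ge c_0:=\bar c^Ne^{-1-\Lambda}$. By \eqref{eq:E}, the data $(E_i,\theta v_i,\beta_i)$ form a counterexample, to which Lemma \ref{lem:collision} applies with the constants $c_0$ and $\Lambda$. This gives $r_{ij}\ge\eta$, and proves \eqref{eq:apriori}.

Finally, take a maximizing sequence with $J\ge N\log\bar c$, normalized by $v_1=0$. Both $\{f_{ij}\ge0\}$ and $\{f_{ij}\le0\}$ have measure at least $c_0$, so they meet a fixed ball of measure greater than $1-c_0$. Thus $f_{ij}(o)$ stays bounded. Along a subsequence, the $f_{ij}$ converge locally uniformly, $v$ and $s$ converge, and the $\beta_i$ converge weakly$^*$ in $L^\infty(\R^k)$. The limit is a configuration, and each $q_i$ passes to the limit.
\end{proof}

\subsection{Variations at a maximizer}
Fix a maximizer with $v_1=0$. We write
\[
b_i:=b_{\beta_i},\qquad\lambda_i:=\frac1{q_i},\qquad e_{ij}:=\frac{v_i-v_j}{r_{ij}}.
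\]
Let $H_{i,j}$ and $H_{i,jl}$ be the first and second partial derivatives of the product $\prod_{j\ne i}h(t_{ij})$ in the variables $t_{ij}$ and $t_{il}$. We regard them as functions on $X$; they are bounded and Lipschitz. We set
\begin{gather*}
\rho_{ij}:=\lambda_iH_{i,j}\ge0,\qquad p_{ij}:=\int\rho_{ij}\,dm,\\
p:=\sum_i\sum_{j\ne i}p_{ij},\qquad W:=\sum_{i<j}p_{ij}r_{ij}.
\end{gather*}
By the choice of $h$,
\begin{equation}\label{eq:support}
\supp\rho_{ij}\subset E_i\cap\{0\le t_{ij}\le\epsilon\}.
\end{equation}

\begin{lemma}\label{lem:first}
The function $f_{ij}$ maximizes $f\mapsto\int(\rho_{ij}-\rho_{ji})f\,dm$ on $\Lip_1(X)$, and $p_{ij}=p_{ji}$. Moreover,
\begin{gather}
\theta\lambda_i\nabla b_i(\theta v_i)=-\sum_{j\ne i}p_{ij}e_{ij}\quad\text{for every }i,\label{eq:balance}\\
\sum_i\lambda_i\Delta b_i(\theta v_i)=W,\label{eq:model}\\
\eta p/2\le W\le N\Lambda/c_0.\label{eq:W}
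\end{gather}
\end{lemma}

\begin{proof}
For $f\in\Lip_1(X)$, replace $f_{ij}$ by $(1-\tau)f_{ij}+\tau f$, and $f_{ji}$ by the negative of this function. The right derivative of $J$ at $\tau=0$ is $\int(\rho_{ij}-\rho_{ji})(f-f_{ij})\,dm$, and it is nonpositive. This proves the first assertion. In view of \eqref{eq:support}, Lemma \ref{lem:potential} applies to $f_{ij}$, and gives $p_{ij}=p_{ji}$.

The gradient of $J$ in the variable $v_i$ is
\[
-\frac12\sum_{j\ne i}(p_{ij}+p_{ji})e_{ij}-\theta\lambda_i\nabla b_i(\theta v_i).
\]
It vanishes, which is \eqref{eq:balance}. Taking the inner product with $v_i$ and summing, we get
\[
W=-\sum_i\lambda_i\ip{\theta v_i}{\nabla b_i(\theta v_i)}.
\]
This gives the upper bound in \eqref{eq:W}, since $|\nabla b_i|\le1$. The lower bound follows from $r_{ij}\ge\eta$. Finally, $J$ is stationary under $\beta_i\mapsto\beta_i(e^{-\tau}\cdot)$, applied to all $i$ at once. By \eqref{eq:dilate} and the last display, this is \eqref{eq:model}.
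\end{proof}

We shall compare the following three quantities. Each sum is over all $i$ and all $j,l\ne i$, including $j=l$.
\begin{align*}
S&:=\sum\lambda_i\int H_{i,jl}\,dm,\\
Q&:=\sum\lambda_i\int H_{i,jl}\,\ip{\nabla f_{ij}}{\nabla f_{il}}\,dm,\\
T&:=\sum\lambda_i\int H_{i,jl}\,\ip{e_{ij}}{e_{il}}\,dm.
\end{align*}

\begin{lemma}\label{lem:Q}
We have $Q\ge W$.
\end{lemma}

\begin{proof}
The chain rule gives $\nabla\rho_{ij}=\lambda_i\sum_lH_{i,jl}\nabla f_{il}$ almost everywhere. By Lemma \ref{lem:potential}(2),
\[
Q=\sum_{i<j}\int\ip{\nabla(\rho_{ij}-\rho_{ji})}{\nabla f_{ij}}\,dm\ge\sum_{i<j}\int(\rho_{ij}f_{ij}+\rho_{ji}f_{ji})\,dm.
\]
Since $f_{ij}\ge r_{ij}/2$ on $\supp\rho_{ij}$ for every ordered pair, the last sum is at least $W$.
\end{proof}

\begin{lemma}\label{lem:S}
Suppose that $\epsilon$ is so small that
\begin{equation}\label{eq:epsilon}
\delta(1-\delta)\epsilon^{-\delta}>\frac{2N\Lambda}{c_0\eta}.
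\end{equation}
Then $p>0$ and $sS\le\delta(2+\Lambda)p$.
\end{lemma}

\begin{proof}
We have $\partial_sJ=-p+\delta(1-\delta)s^{-\delta}$. If $s=\epsilon$, this is positive by \eqref{eq:W} and \eqref{eq:epsilon}, contrary to maximality. So $s>\epsilon$, and $p=\delta(1-\delta)s^{-\delta}>0$. In particular, $sp\le\delta(1+\Lambda)$. The second derivative satisfies
\[
0\ge\partial_s^2J=S-\sum_i\Big(\sum_{j\ne i}p_{ij}\Big)^2-\frac{\delta p}s.
\]
Therefore $sS\le sp^2+\delta p\le\delta(2+\Lambda)p$.
\end{proof}

\subsection{Comparison of angles}
The next lemma says that, where two faces of $E_i$ meet, their normals make an angle which is almost as large as the corresponding angle in the configuration $v$.

\begin{lemma}\label{lem:angle}
With $C_1:=8/\eta+16\Lambda/\eta^2$, we have
\[
T\ge(1+C_1s)Q-C_1sS.
\]
\end{lemma}

\begin{proof}
Let $x$ be a point at which all $f_{ij}$ are differentiable. Fix $i$ and $j,l\ne i$, and put $\sigma:=\ip{\nabla f_{ij}(x)}{\nabla f_{il}(x)}$. It suffices to prove that
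\begin{equation}\label{eq:pointwise}
H_{i,jl}(x)\,\big[(1+C_1s)(1-\sigma)-(1-\ip{e_{ij}}{e_{il}})\big]\ge0.
\end{equation}
We may assume that $H_{i,jl}(x)\ne0$. Then $t_{ij}(x)$ and $t_{il}(x)$ lie in $(0,\epsilon)$, and all factors of $H_i(x)$ are positive. Hence $\rho_{ij}(x)>0$ and $\rho_{il}(x)>0$.

By Lemma \ref{lem:potential}(3) and \eqref{eq:support}, there is $y_j\in\supp\rho_{ji}\subset E_j$ with
\[
\ell_j:=d(x,y_j)=f_{ij}(x)+f_{ji}(y_j)\in[r_{ij}+2s,\ r_{ij}+2s+2\epsilon],
\]
and $-\nabla f_{ij}(x)$ is the unit initial vector of a minimal geodesic from $x$ to $y_j$. If $j=l$, it follows that $\sigma=1$, and the bracket in \eqref{eq:pointwise} vanishes.

Suppose that $j\ne l$. Then $H_{i,jl}(x)>0$. Choose $y_l\in E_l$ and $\ell_l$ in the same way. By \eqref{eq:E} and $\epsilon\le s$,
\[
d(y_j,y_l)\ge r_{jl}+2s,\qquad|\ell_j-\ell_l|\le|r_{ij}-r_{il}|+2s.
\]
Proposition \ref{prop:facts}(3) and the triangle inequality $r_{jl}\ge|r_{ij}-r_{il}|$ give
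\begin{align*}
2\ell_j\ell_l(1-\sigma)&\ge d(y_j,y_l)^2-(\ell_j-\ell_l)^2\\
&\ge(r_{jl}+2s)^2-(|r_{ij}-r_{il}|+2s)^2\\
&\ge r_{jl}^2-(r_{ij}-r_{il})^2=2r_{ij}r_{il}(1-\ip{e_{ij}}{e_{il}}).
\end{align*}
Since $\ell_j\ell_l\le(1+4s/\eta)^2r_{ij}r_{il}\le(1+C_1s)r_{ij}r_{il}$, we obtain \eqref{eq:pointwise}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The constants $\theta,\Lambda,c_0,\eta,C_1$ do not depend on $\delta$ and $\epsilon$. Choose $\delta$ so that
\[
2C_1\delta(2+\Lambda)/\eta<1-\theta^2,
\]
and then choose $\epsilon$ satisfying \eqref{eq:epsilon}. By Lemma \ref{lem:S} and \eqref{eq:W}, we have $0<p\le2W/\eta$. Lemmas \ref{lem:Q}, \ref{lem:S} and \ref{lem:angle} now yield
\begin{equation}\label{eq:T}
T\ge W-C_1\delta(2+\Lambda)p>\theta^2W.
\end{equation}

For $w\in\R^k$, we perturb the maximizer by
\[
f_{ij}\mapsto f_{ij}-\ip w{e_{ij}},\qquad v_i\mapsto v_i+w,
\]
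keeping $\beta$ and $s$. The result is a configuration with the same $r_{ij}$. Denote the corresponding values by $q_i(w)$ and $J(w)$; they are smooth near $w=0$. By \eqref{eq:balance},
\[
\lambda_i\nabla q_i(0)=-\sum_{j\ne i}p_{ij}e_{ij}-\theta\lambda_i\nabla b_i(\theta v_i)=0\quad\text{for every }i.
\]
Therefore, using \eqref{eq:model} and \eqref{eq:T}, we find
\[
\Delta J(0)=\sum_i\lambda_i\Delta q_i(0)=T-\theta^2\sum_i\lambda_i\Delta b_i(\theta v_i)=T-\theta^2W>0.
\]
This is impossible, because $J(w)$ has a maximum at $w=0$. Hence no counterexample exists.
\end{proof}

\section{The case of equality}\label{sec:equality}

In this section we prove Theorem \ref{thm:unique}, and assume its hypotheses throughout. The method is to deform the sets $A_i$ and apply Theorem \ref{thm:main} to nearby simplices.

\subsection{Deformations of an optimal family}
We keep the notation $r_{ij}$ and $e_{ij}$, and now set
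\begin{gather*}
b_i(z):=\gamma^{N-1}(B_i+z),\qquad\lambda_i:=e^{|v_i|^2/2-c_i},\\
\omega_i(y):=\lambda_i\phi_{N-1}(y+v_i)=\phi_{N-1}(y)e^{-\ip y{v_i}-c_i}.
\end{gather*}
Thus $B_i$ is the set on which $\omega_i=\min_j\omega_j$. By affine independence, any two cells share a facet. Hence
\[
p_{ij}:=\int_{B_i\cap B_j}\omega_i\,d\mathcal H^{N-2}
\]
is positive and symmetric in $i,j$. We again put $W:=\sum_{i<j}p_{ij}r_{ij}$.

On $B_i\cap B_j$, the outer normal of $B_i$ is $-e_{ij}$, and $\nabla\omega_i-\nabla\omega_j=-(v_i-v_j)\omega_i$. The divergence theorem therefore gives
\begin{align}
\lambda_i\nabla b_i(v_i)&=-\sum_{j\ne i}p_{ij}e_{ij},\label{eq:b1}\\
\sum_i\lambda_i\nabla^2b_i(v_i)(y,y)&=\sum_{i<j}\frac{p_{ij}}{r_{ij}}\ip{v_i-v_j}y^2.\label{eq:b2}
\end{align}
Define a linear map $L:\R^{N-1}\to\{\mu\in\R^N\mid\sum_i\mu_i=0\}$ by
\[
(Ly)_i:=-\lambda_i\ip{\nabla b_i(v_i)}y=\sum_{j\ne i}\frac{p_{ij}}{r_{ij}}\ip{v_i-v_j}y.
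\]
The sum $\sum_i(Ly)_i\ip{v_i}y$ equals the right-hand side of \eqref{eq:b2}, which is positive for $y\ne0$. So $L$ is bijective.

\begin{lemma}\label{lem:deform}
For small $\tau\ge0$, let $A_i^\tau\subset\R^n$ be Borel sets with $A_i^0=A_i$.
\begin{enumerate}
\item Suppose that $v_i^\tau\to v_i$, that $d(A_i^\tau,A_j^\tau)\ge|v_i^\tau-v_j^\tau|$, and that
\[
\lambda_i\big(\gamma^n(A_i^\tau)-b_i(v_i^\tau)\big)=\mu_i\tau^\nu+o(\tau^\nu)
\]
for all $i$, where $\nu\in\{1,2\}$. Then $\sum_i\mu_i\le0$.
\item Suppose that each $\gamma^n(A_i^\tau)$ has a right derivative at $0$, and that $d(A_i^\tau,A_j^\tau)\ge r_{ij}-\tau\ell_{ij}-o(\tau)$ for $i<j$, where $\ell_{ij}\in\R$. Then
\[
\frac d{d\tau}\Big|_{\tau=0+}\sum_i\lambda_i\gamma^n(A_i^\tau)\le\sum_{i<j}p_{ij}\ell_{ij}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\sum_i\mu_i>0$, there is $y$ with $\mu_i+(Ly)_i>0$ for all $i$. For small $\tau>0$, we then have $\gamma^n(A_i^\tau)>b_i(v_i^\tau+\tau^\nu y)$ for all $i$. This contradicts Theorem \ref{thm:main}.

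(2) Let $\epsilon>0$. The edge lengths of a nondegenerate simplex can be varied freely, so there is a smooth curve $v^\tau$ with $v^0=v$ and $|v_i^\tau-v_j^\tau|=r_{ij}-\tau(\ell_{ij}+\epsilon)$. By \eqref{eq:b1}, the derivative of $\sum_i\lambda_ib_i(v_i^\tau)$ at $0$ is $\sum_{i<j}p_{ij}(\ell_{ij}+\epsilon)$. Apply (1) with $\nu=1$, and let $\epsilon\to0$.
\end{proof}

\subsection{Recovering the simplex and the cells}
Set $M_i:=\lambda_i\int_{A_i}x\,d\gamma^n(x)$. For $\xi\in\R^n$, the derivative of $\lambda_i\gamma^n(A_i+\tau\xi)$ at $0$ is $-\ip{M_i}\xi$. So Lemma \ref{lem:deform}(2), applied to common translations, gives $\sum_iM_i=0$. We can therefore define a linear map $U:\R^n\to\R^{N-1}$ by
\[
(LU\xi)_i=\ip{M_i}\xi.
\]
Put $z_i:=U^*v_i$. Then $M_i=\sum_{j\ne i}(p_{ij}/r_{ij})(z_i-z_j)$, and hence
\[
W':=\sum_i\ip{M_i}{z_i}=\sum_{i<j}\frac{p_{ij}}{r_{ij}}|z_i-z_j|^2.
\]

\begin{lemma}\label{lem:isometry}
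We have $|z_i-z_j|=r_{ij}$ for all $i,j$. Consequently $UU^*=\mathrm{id}$ and $W'=W$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:deform}(2) for $A_i^\tau=(1+\tau)A_i$ gives
\[
W\le\sum_i\lambda_i\int_{A_i}(|x|^2-n)\,d\gamma^n.
\]
Next, for a unit vector $\xi$, take $A_i^\tau=A_i+\tau\xi$ and $v_i^\tau=v_i+\tau U\xi$. The first order terms cancel for each $i$, by the definition of $U$. Lemma \ref{lem:deform}(1) with $\nu=2$ and \eqref{eq:b2} give
\[
\sum_i\lambda_i\int_{A_i}(\ip x\xi^2-1)\,d\gamma^n\le\sum_{i<j}\frac{p_{ij}}{r_{ij}}\ip{z_i-z_j}\xi^2.
\]
Summing over an orthonormal basis, we obtain $W\le W'$. Finally, Lemma \ref{lem:deform}(2) for $A_i^\tau=A_i-\tau z_i$ gives $W'\le\sum_{i<j}p_{ij}|z_i-z_j|$. Therefore
\[
\sum_{i<j}\frac{p_{ij}}{r_{ij}}\big(|z_i-z_j|-r_{ij}\big)^2=W'+W-2\sum_{i<j}p_{ij}|z_i-z_j|\le0.
\]
This proves the first assertion. By polarization, $U^*$ preserves the inner products of the basis vectors $v_i-v_N$, so it is an isometry.
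\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Put $A_i':=A_i-z_i$ and
\[
\tilde\omega_i(x):=\lambda_i\phi_n(x+z_i)=\phi_n(x)e^{-\ip{Ux}{v_i}-c_i},\qquad\tilde\omega:=\min_i\tilde\omega_i.
\]
Then $\{\tilde\omega_i=\tilde\omega\}=U^{-1}(B_i)$. Since $Uz_i=v_i$, we have
\begin{equation}\label{eq:mass}
\int_{A_i'}\tilde\omega_i\,dx=\lambda_i\gamma^{N-1}(B_i+v_i)=\int_{U^{-1}(B_i)}\tilde\omega_i\,dx.
\end{equation}

Let $\xi$ be a smooth, compactly supported, $1$-Lipschitz vector field on $\R^n$, and let $0<\epsilon<1$. For $0\le\tau<1$, consider
\[
A_i^\tau:=\{x+(1-\tau)z_i+\tau\epsilon\,\xi(x)\mid x\in A_i'\}.
\]
Let $x\in A_i'$ and $x'\in A_j'$ with $i\ne j$, and write $y=x-x'$ and $z=z_i-z_j$. Since $|y+z|\ge r_{ij}=|z|$,
\begin{align*}
|y+(1-\tau)z|^2&=(1-\tau)|y+z|^2+\tau|y|^2-\tau(1-\tau)|z|^2\\
&\ge(1-\tau)^2r_{ij}^2+\tau|y|^2.
\end{align*}
By the Cauchy--Schwarz inequality, it follows that
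\[
|y+(1-\tau)z|\ge\sqrt{1-\tau\epsilon^2}\,(1-\tau)r_{ij}+\tau\epsilon|y|.
\]
As $|\xi(x)-\xi(x')|\le|y|$, we get $d(A_i^\tau,A_j^\tau)\ge\sqrt{1-\tau\epsilon^2}\,(1-\tau)r_{ij}$. Lemma \ref{lem:deform}(2) now gives
\[
W'+\epsilon\sum_i\int_{A_i'}\operatorname{div}(\tilde\omega_i\xi)\,dx\le\Big(1+\frac{\epsilon^2}2\Big)W.
\]
We cancel $W'=W$, divide by $\epsilon$ and let $\epsilon\to0$. Doing the same for $-\xi$, we conclude that $\sum_i\int_{A_i'}\operatorname{div}(\tilde\omega_i\xi)\,dx=0$.

This says that the function $u:=\sum_i\tilde\omega_i1_{A_i'}$ has the bounded distributional gradient $\sum_i1_{A_i'}\nabla\tilde\omega_i$. So $u$ has a continuous representative. For this representative, $u/\tilde\omega$ takes values in $\{0\}\cup[1,\infty)$ and is not identically zero. Since $\R^n$ is connected, $u\ge\tilde\omega$. By \eqref{eq:mass}, the two functions have the same integral, so $u=\tilde\omega$. Hence $A_i'\subset U^{-1}(B_i)$ up to a null set, and \eqref{eq:mass} shows that these sets agree up to a null set. Translating by $z_i$ completes the proof.
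\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Calculating the separation distance}

\begin{lemma}\label{lem:solve}
For $\kappa\in\mathcal K_N$, there are $a\in\R^N$ and $r>0$ with $\Psi_i(a,r)=\kappa_i$ for all $i$.
\end{lemma}

\begin{proof}
Consider the pairs $(a,r)$ with $\sum_ia_i=0$, $r\ge0$ and $\Psi_i(a,r)\ge\kappa_i$ for all $i$. They form a compact set, since $\Psi_i(a,r)\le\Phi((a_i-a_j)/\sqrt2-r/2)$ for $j\ne i$. By Lemma \ref{lem:laguerre}, there is $a$ with $\Psi_i(a,0)=\kappa_i/\sum_j\kappa_j>\kappa_i$. So the set contains a pair with $r>0$.

Take a pair with the largest $r$. Suppose that $\Psi_l(a,r)>\kappa_l$ for some $l$. Decreasing $a_l$ slightly makes all $N$ inequalities strict, and then $r$ can be increased. This is a contradiction, since adding a constant to all $a_i$ does not change $\Psi$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:sep} and \ref{thm:curv}]
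Let $(a,r)$ be any solution as in Lemma \ref{lem:solve}. Identify $\R^{N-1}$ with the hyperplane $\{\sum_ix_i=0\}$ of $\R^N$, and let $\hat e_i$ be the orthogonal projection of the $i$-th standard basis vector onto it. For $t>0$, put $v_i=t\hat e_i/\sqrt2$ and $c_i=ta_i/\sqrt2$. Then $|v_i-v_j|=t$ for $i\ne j$, and $B_i(v,c)+v_i=C_i(a,t)\cap\R^{N-1}$. The cones $C_i(a,t)$ are invariant in the direction $(1,\dots,1)$, so
\begin{equation}\label{eq:regular}
\gamma^{N-1}(B_i(v,c)+v_i)=\Psi_i(a,t).
\end{equation}
Taking $t=r$ and using monotonicity, we get $\Sep(\Gamma^n;\kappa)\ge r$ for $N-1\le n\le\infty$.

Now let $t>r$. For small $\epsilon>0$, we have $\Psi_i(a,t)<\kappa_i-\epsilon$ for all $i$. By \eqref{eq:regular} and Theorem \ref{thm:main}, every $1$-curved space $X$ satisfies $\Sep(X;\kappa-\epsilon)\le t$. If $X$ is $K$-curved, then $\sqrt KX$ is $1$-curved. Hence $\Sep(Y;\kappa-\epsilon)\le t/\sqrt K$ for every $Y$ dominated by a $K$-curved space. Applying Theorem \ref{thm:limit} and letting $t\to r$, we obtain
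\[
\Sep(P;\kappa)\le r/\sqrt K
\]
for every $P$ as in Theorem \ref{thm:curv}. In particular, $\Sep(\Gamma^n;\kappa)\le r$ for all $n\le\infty$. Thus $r=\Sep(\Gamma^\infty;\kappa)$, which also shows that $r$ is unique. The equality case in Theorem \ref{thm:curv} follows by scaling.

It remains to prove the strict inequality. Suppose that $\Sep(\Gamma^n;\kappa)=r$ with $n<\infty$. Take closed sets $A_i^\nu\subset\R^n$ with $\gamma^n(A_i^\nu)\ge\kappa_i$ and $\min_{i\ne j}d(A_i^\nu,A_j^\nu)\to r$ as $\nu\to\infty$. They all meet a fixed ball. So, along a subsequence, $d(\cdot,A_i^\nu)$ converges locally uniformly to a $1$-Lipschitz function $d_i$, and $d_i+d_j\ge r$ for $i\ne j$. The sets $\{d_i=0\}$ have mutual distances at least $r$. They have measures at least $\kappa_i$ by Fatou's lemma. Choosing subsets of measure exactly $\kappa_i$ and applying Theorem \ref{thm:unique}, we get $n\ge N-1$.
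\end{proof}

\begin{remark}
In \cite{EKM}, the separation distance is extended to infinite sequences $\kappa$. If $\kappa_i>0$ for all $i$ and $\sum_i\kappa_i\le1$, then
\[
\Sep(\Gamma^\infty;\kappa)=\lim_{N\to\infty}R(\kappa_1,\dots,\kappa_N).
\]
The inequality $\le$ is monotonicity in $\kappa$. The reverse inequality holds because $\kappa-\epsilon$ has only finitely many positive terms.
\end{remark}

We also obtain the exact asymptotics for the unit spheres with their intrinsic metrics.

\begin{corollary}
For $\kappa\in\mathcal K_N$ and $n\ge2$, we have
\[
\Sep(\mathbb S^n(1);\kappa)\le\frac{R(\kappa)}{\sqrt{n-1}},\qquad\lim_{n\to\infty}\sqrt n\,\Sep(\mathbb S^n(1);\kappa)=R(\kappa).
\]
\end{corollary}

\begin{proof}
The sphere $\mathbb S^n(1)$ is $(n-1)$-curved, which gives the upper bound. The projection of $\mathbb S^n(\sqrt n)$ to the first $N$ coordinates is $1$-Lipschitz, and the image measure converges weakly to $\gamma^N$. Let $(a,r)$ be as in Lemma \ref{lem:solve} and let $0<t<r$. For large $n$, the inverse images of the cones $C_i(a,t)$ have measures greater than $\kappa_i$. Their mutual distances are at least $t$.
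\end{proof}

\subsection{The multi-bubble inequality}
We pass through a functional inequality. For a matrix $A$, let $\|A\|_*$ denote the sum of its singular values.

\begin{proposition}\label{prop:functional}
Let $Z$ and $G$ be random vectors with laws $\gamma^n$ and $\gamma^k$, and with an arbitrary joint law. For every bounded Lipschitz map $F:\R^n\to\R^k$,
\[
\mathbb E\ip{F(Z)}G\le\int\|DF\|_*\,d\gamma^n.
\]
\end{proposition}

\begin{proof}
We first consider a step function $F=\sum_iv_i1_{\Omega_i}$, where the $v_i$ are distinct and the partition $\Omega$ is polyhedral. That is, each $\Omega_i$ is a finite union of $n$-dimensional convex polyhedra, and the interiors are disjoint. We claim that
\begin{equation}\label{eq:polyhedral}
\mathbb E\ip{F(Z)}G\le\Per_v(\Omega).
\end{equation}
Put $u_i:=\gamma^n(\Omega_i)>0$. For $t>0$, the sets
\[
A_i^t:=\{x\in\Omega_i\mid d(x,\Omega_j)\ge t|v_i-v_j|\ \text{ for all }j<i\}
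\]
satisfy $d(A_i^t,A_j^t)\ge t|v_i-v_j|$. Outside an $O(t)$-neighborhood of the faces of codimension two, the removed part consists of slabs along the interfaces. Hence
\[
\gamma^n(A_i^t)=u_i-t\ell_i+o(t),\quad\text{where }\sum_i\ell_i=\Per_v(\Omega).
\]
Let $\beta_i(y):=\mathbb P(Z\in\Omega_i\mid G=y)$ and $\mu_i:=\int\beta_i(y)\ip y{v_i}\,d\gamma^k(y)$. Then $\sum_i\mu_i=\mathbb E\ip{F(Z)}G$.

Suppose that \eqref{eq:polyhedral} fails. Then there are $\epsilon\in(0,1)$ and numbers $\alpha_i$ with $\sum_i\alpha_i=0$ such that $\ell_i<(1-\epsilon)\mu_i-\alpha_i$ for all $i$. For small $t$, the functions $\beta_i^t:=(1-\epsilon)\beta_i+\epsilon u_i+t\alpha_i$ form a partition of unity, and
\[
b_{\beta_i^t}(tv_i)=u_i-t\big((1-\epsilon)\mu_i-\alpha_i\big)+o(t)<\gamma^n(A_i^t)
\]
for all $i$. This contradicts Theorem \ref{thm:main}, and proves \eqref{eq:polyhedral}.

Next, let $F$ be continuous, compactly supported and piecewise affine. On each simplex $\Sigma$ of its triangulation, write $F(x)=y_0+\sum_l\sigma_l\ip x{\xi_l}\zeta_l$ by the singular value decomposition, with $\sigma_l\ge0$ and orthonormal systems $(\xi_l)$ and $(\zeta_l)$. For $\nu\in\mathbb N$, define
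\[
F_\nu(x):=y_0+\sum_l\sigma_l\frac{\lfloor\nu\ip x{\xi_l}\rfloor}\nu\,\zeta_l\qquad(x\in\Sigma),
\]
and put $F_\nu:=0$ outside the simplices. These are polyhedral step functions, and they converge uniformly to $F$. Inside $\Sigma$, the function $F_\nu$ jumps by $\sigma_l/\nu$ across parallel hyperplanes at spacing $1/\nu$. The contribution of these jumps to the right-hand side of \eqref{eq:polyhedral} is a Riemann sum converging to $\sum_l\sigma_l\gamma^n(\Sigma)$. The faces of the triangulation contribute $O(1/\nu)$, since $F$ is continuous. So \eqref{eq:polyhedral} gives the proposition for $F$.

Finally, a bounded Lipschitz map is a limit of such piecewise affine maps in $W^{1,2}(\gamma^n)$, and both sides of the inequality are continuous in this norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bubble}]
We may assume that $\Per_v(\Omega)<\infty$. Let $G$ have law $\gamma^k$. Given $G\in B_i$, let $Z$ have the law of $\gamma^n$ conditioned on $\Omega_i$. Then $Z$ has law $\gamma^n$. Put $F:=\sum_iv_i1_{\Omega_i}$. Applying the divergence theorem on each cell $B_i$, we get
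\[
\mathbb E\ip{F(Z)}G=\sum_i\int_{B_i}\ip y{v_i}\,d\gamma^k(y)=\Per_v(B).
\]
By the structure theorem for partitions into sets of finite perimeter \cite[Section 4.4]{AFP}, the distributional derivative of $F$ is the measure
\[
DF=\sum_{i<j}(v_j-v_i)\otimes n_{ij}\ \mathcal H^{n-1}\lfloor_{\partial^*\Omega_i\cap\partial^*\Omega_j},
\]
where $n_{ij}$ is the outer unit normal of $\Omega_i$. Thus $\int\phi_n\,d\|DF\|_*=\Per_v(\Omega)$.

Let $P_t$ be the Ornstein--Uhlenbeck semigroup, with kernel $k_t(x,y)$ with respect to Lebesgue measure. The map $P_tF$ is bounded and Lipschitz, and
\[
DP_tF(x)=e^{-t}\int k_t(x,y)\,dDF(y),\qquad\int k_t(x,y)\,d\gamma^n(x)=\phi_n(y).
\]
By Proposition \ref{prop:functional} and the triangle inequality for $\|\cdot\|_*$,
\[
\mathbb E\ip{P_tF(Z)}G\le\int\|DP_tF\|_*\,d\gamma^n\le\Per_v(\Omega).
\]
Since $P_tF\to F$ in $L^2(\gamma^n)$ as $t\to0$, we conclude that $\Per_v(B)\le\Per_v(\Omega)$.
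\end{proof}

\end{document}
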